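\documentclass[11pt, leqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\N}{\mathrm N}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\ring}{{\mathfrak o}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fD}{{\mathfrak D}}
\newcommand{\be}{\mathbf e}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\psum}{\sideset{}{'}\sum}

\begin{document}

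\title[Ternary quadratic polynomials]{Finiteness theorems for ternary quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are only finitely many similarity classes of regular totally positive ternary quadratic polynomials, when the conductor is arbitrary and the ground field ranges over all totally real number fields of all degrees. The same holds if any fixed number of exceptions is allowed, and we bound the number of exceptions from below. Over $\z$, we also determine exactly which sets of integers are represented by only finitely many classes of positive ternary integral quadratic polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Let $f(\bx)$ be a quadratic polynomial with rational coefficients and positive definite quadratic part $Q$. A basic arithmetic question is which numbers $f$ {\em represents}, that is, which values it takes at integral points. We call $f$ {\em integral} if these values are integers, and {\em positive} if the least of them, $m_f$, is nonnegative. It is {\em regular} if it represents every number that it represents over $\R$ and over all $\z_p$. Two polynomials are {\em equivalent} if they differ by an invertible integral affine substitution. One can write $f(\bx)=Q(\bx+\bv)+c$, and the denominator of $\bv$ is the {\em conductor} of $f$.

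Watson \cite{wa} proved that only finitely many classes of primitive positive ternary quadratic forms are regular, and that the number of exceptions to regularity grows with the discriminant. Chan and Oh \cite{co} obtained two finiteness theorems for inhomogeneous polynomials. The first says that, for each $k$, only finitely many classes of positive ternary integral quadratic polynomials represent all integers $\geq k$. The second says that only finitely many primitive ternary triangular forms are regular; these forms were later classified by Kim and Oh \cite{ko}. Chan and Ricci \cite{cr} extended the second theorem to polynomials of any {\em fixed} conductor. For sums of $m$-gonal numbers, whose conductor grows with $m$, He and Kane \cite{hk} showed that regularity bounds $m$, and Kim \cite{ki} made the bound explicit.

Over totally real number fields, the results known to us concern homogeneous forms. Chan and Icaza \cite{ci} proved the analogue of Watson's theorem, with a bounded number of exceptions, over each fixed field. Kala and Yatsyna \cite{ky} showed that only finitely many fields of a given degree carry a universal ternary lattice. Very recently Kala, Kominers, Oller, and Yatsyna \cite{kkoy} removed the restriction on the degree and so proved Kitaoka's conjecture. Regular lattices over varying real quadratic fields are studied in \cite{kp}.

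In this paper neither the conductor nor the field is fixed. We use the language of cosets from \cite[\S 4]{co}. Let $F$ be a totally real number field with ring of integers $\ring$. A {\em coset} over $F$ will always mean a set $X=L+\bv$, where $L$ is an $\ring$-lattice on a totally positive definite ternary quadratic space $(V,Q)$ over $F$ and $\bv\in V$. Two cosets are {\em similar} if they become isometric after $Q$ is scaled by a totally positive number. An {\em exception} of $X$ is a totally positive $a\in F$ which lies in $Q(L_\p+\bv)$ for every prime ideal $\p$ but not in $Q(X)$. Let $e(X)\leq\infty$ be the number of principal ideals generated by exceptions. Thus $X$ is regular when $e(X)=0$.

\begin{thm}\label{main}
Let $k$ be a nonnegative integer. Up to isomorphism and similarity, there are only finitely many pairs $(F,X)$ in which $F$ is a totally real number field and $X$ is a ternary coset over $F$ with $e(X)\leq k$.
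\end{thm}

This follows from two lower bounds for $e(X)$. Let $n$, $\Delta$, and $R$ be the degree, discriminant, and regulator of $F$. Put $b(\bx,\by)=Q(\bx+\by)-Q(\bx)-Q(\by)$, and let $\fn$ be the fractional ideal generated by the differences of elements of $Q(X)$. Taking second differences shows that $b(L,L)\subseteq\fn$. So the volume of $(L,b)$ is $\fD\fn^3$ for an integral ideal $\fD$. Its norm $D=\N\fD$ is a similarity invariant.

\begin{thm}\label{bounds}
Let $X$ be a ternary coset over $F$.
\begin{enumerate}
\item[(1)] If $\epsilon>0$ and $\Delta D$ is sufficiently large in terms of $n$ and $\epsilon$, then
$$e(X)\geq R\,(\Delta^{3/2}D)^{1-\epsilon}.$$
This remains true if we count only the exceptions that are totally greater than some element of $Q(X)$.
\item[(2)] If $n$ exceeds an absolute constant, then $e(X)\geq\Delta^{1/4}$.
\end{enumerate}
\end{thm}

For $F=\q$ we obtain the following statement. It contains both theorems of Chan and Oh, and the finiteness theorems of \cite{cr} and \cite{hk}.

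\begin{cor}\label{overz}
Let $f$ be a positive ternary integral quadratic polynomial such that the differences of its values generate $\z$, and let $D$ be its Hessian determinant.
\begin{enumerate}
\item[(1)] If $f$ represents all but at most $k$ of the integers $>m_f$ that it represents over every $\z_p$, then $D\ll_\epsilon(k+1)^{1+\epsilon}$.
\item[(2)] If $f$ represents all but at most $k$ of the integers $>m_f$, then $D\ll k+1$.
\end{enumerate}
\end{cor}

One may also ask which sets can replace $\{k,k+1,\ldots\}$ in the first theorem of Chan and Oh. Call a set $S$ of nonnegative integers {\em flat} if $S\subseteq g_0(\z^2)\cup g_1(\z^2)$ for two positive binary integral quadratic polynomials $g_0,g_1$ with the same positive definite quadratic part.

\begin{thm}\label{sets}
For a set $S$ of nonnegative integers, the following are equivalent.
\begin{enumerate}
\item[(1)] Only finitely many equivalence classes of positive ternary integral quadratic polynomials represent every element of $S$.
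\item[(2)] $S$ is not flat.
\item[(3)] Some finite subset of $S$ is not flat.
\end{enumerate}
These conditions hold for the primes and for the cubes, but not for the squares.
\end{thm}

Theorem \ref{sets} is proved in Section \ref{givenset}, which is independent of the rest. Section \ref{local} contains the local theory. Theorem \ref{bounds}(1) is proved in Section \ref{fixed}. Following Watson, we compare the number of locally represented values in a region with the number of points of $X$ available to represent them. When the degree grows, a loss of $C^n$ in this comparison cannot be afforded. Section \ref{lines} supplies a sufficiently sharp count of lines of small height. In Section \ref{large} we combine it with Zimmert's method \cite{zi} and the Odlyzko--Poitou discriminant bound to prove Theorem \ref{bounds}(2) and Theorem \ref{main}.

Our reference for lattices is \cite{om}. We write $\N$ for the absolute norm, $\fd$ for the different of $F$, and $a_1,\ldots,a_n$ for the conjugates of $a\in F$. For a prime ideal $\p$ we put $q=\N\p$.

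\section{Polynomials Representing a Given Set}\label{givenset}

We begin with a normal form.

\begin{lem}\label{selling}
Every positive ternary integral quadratic polynomial $f$ is equivalent to
$$m_f+\sum_{\substack{0\leq i,j\leq 3\\ i\neq j}}a_{ij}\binom{x_i-x_j}{2},$$
where $x_0=0$ and the $a_{ij}$ are nonnegative elements of $\frac12\z$.
\end{lem}
\begin{proof}
After a translation, $f=Q+l+m_f$ with $l$ a linear form, and $l(\z^3)\subseteq\frac12\z$. By Selling reduction \cite{cs}, $\z^3$ has generators $\be_0,\ldots,\be_3$ with sum zero such that $p_{ij}=-\frac12b(\be_i,\be_j)\geq0$ for $i\neq j$. Then $Q(\sum x_i\be_i)=\sum_{i<j}p_{ij}(x_i-x_j)^2$. For $I\subseteq\{0,1,2,3\}$, the inequalities $f(\pm\sum_{i\in I}\be_i)\geq m_f$ say that
$$\Big|\sum_{i\in I}l(\be_i)\Big|\leq\sum_{i\in I,\,j\notin I}p_{ij}.$$
By the max-flow min-cut theorem in the form of \cite{ga}, there are $l_{ij}=-l_{ji}\in\frac12\z$ with $|l_{ij}|\leq p_{ij}$ and $\sum_jl_{ij}=l(\be_i)$. Take $a_{ij}=p_{ij}-l_{ij}$.
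\end{proof}

\begin{proof}[Proof of Theorem \ref{sets}]
Suppose that $S$ is covered by $g_0$ and $g_1$. For all large integers $M$, the polynomial
$$(1-z)g_0(x,y)+zg_1(x,y)+Mz(z-1)$$
is positive and integral, has positive definite quadratic part, and represents $S$. Its discriminant tends to infinity with $M$. Hence (1) implies (2).

Let $S_0\subseteq S$ be finite and not flat, and let $f$ be a polynomial in the form of Lemma \ref{selling} which represents $S_0$. If $a_{ij}>\max S_0$, then $f(\bx)\in S_0$ forces $x_i-x_j\in\{0,1\}$, and the restrictions of $f$ to these two planes show that $S_0$ is flat. So $m_f$ and all $a_{ij}$ are at most $\max S_0$. Hence (3) implies (1).

Suppose that $S\neq\emptyset$ and that every finite subset of $S$ is flat. By the first paragraph, for each $k\geq\min S$ there is a polynomial $f_k$ in normal form which represents $S\cap[0,k]$ and has some $a_{ij}>k$. Pass to a subsequence along which the minimum is constant and each $a_{ij}$ is constant or tends to infinity. Let $f$ be its first member. If $s\in S$ and $k$ is large, then $f_k(\bx)=s$ for some $\bx$, and all terms with unbounded coefficients vanish at $\bx$. Thus $f(\bx)=s$, and $x_i-x_j\in\{0,1\}$ for a pair $(i,j)$ independent of $s$. So $S$ is flat. Hence (2) implies (3).

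The squares are clearly flat. Let $r\in\{1,3\}$, and let $g_i=Q_0(\bx+\bv_i)+c_i$ for $i=0,1$, where the binary form $Q_0$ splits over the imaginary quadratic field $E$. For a large prime $p$ inert in $E$, no value of $g_i-c_i$ has odd order at $p$. Choose distinct large inert primes $p_0,p_1\equiv-1\bmod3$. By Dirichlet's theorem there is a large inert prime $\ell$ with $\ell^r\equiv c_i+p_i\bmod p_i^2$ whenever $c_i\neq0$. Then $\ell^r-c_i$ has odd order at $p_i$ or at $\ell$, so neither $g_i$ represents $\ell^r$.
\end{proof}

\section{Local Representations by Cosets}\label{local}

Let $X=L+\bv$ be a coset, and let $\nu$ generate $\fn_\p$. In a basis of $L_\p$,
$$f_\p(\bz)=\nu^{-1}\big(Q(\bv+\bz)-Q(\bv)\big)$$
is a polynomial map $\ring_\p^3\to\ring_\p$ which is not constant modulo $\p$. We call it {\em universal} if it is onto. Its Hessian matrix $A_\p$ is integral, and $\det A_\p$ generates $\fD_\p$. Let $\fm\supseteq\fD$ be the ideal generated locally by the $2\times2$ minors of the $A_\p$. In this section $\pi$ is a prime element at $\p$, $u$ is a unit, and $\varphi(x,y)$ is the norm form of the unramified quadratic extension of $F_\p$. The nonzero values of $\varphi$ on $\ring_\p^2$ are the elements of $\ring_\p$ of even order.

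\begin{lem}\label{types}
{\rm(1)} We have $\fD_\p\subseteq2\ring_\p$, except possibly when $q=2$ and $f_\p$ is universal, in which case $\fD_\p\subseteq2\p^{-1}\ring_\p$.

{\rm(2)} If $f_\p$ is not universal, then its coefficients are integral. After an affine change of variables and subtraction of a constant, one of the following holds:
\begin{enumerate}
\item[(A)] $f_\p=\varphi(x,y)+\pi g(z)$, where $g(\ring_\p)\subseteq\ring_\p$;
\item[(B)] $f_\p\equiv ux^2\bmod\p$;
\item[(C)] $q$ is even and $f_\p\equiv u(x^2+x)\bmod\p$.
\end{enumerate}
The congruences are coefficientwise. In cases {\rm(B)} and {\rm(C)} we have $\fD_\p\subseteq2\p^2\ring_\p$ and $\p\mid\fm$, and $\p^2\mid\fm$ if $q$ is even.

{\rm(3)} If $q$ is even, then $f_\p$ represents a whole residue class modulo $16$.
\end{lem}
\begin{proof}
Write $f=f_\p$ and $A=A_\p$. The mixed coefficients of $f$ are entries of $A$, so they are integral. On a coordinate axis $f$ has the form $at^2+a't$, where $a+a'$ and $at(t-1)$ are integral for all $t\in\ring_\p$. Thus $a$ and $a'$ are integral unless $q=2$ and $\ord_\p a=-1$. In that case $\pi(at^2+a't-c)\equiv t^2+t$ for every $c\in\ring_\p$, and $f$ is universal by Hensel's lemma. Since $\det A$ lies in the ideal generated by $2$ and the diagonal entries of $A$, (1) follows.

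Suppose that $f$ has integral coefficients. If $A$ has rank at least two modulo $\p$, we split off a unimodular plane and complete the square. This gives $f=xy+g_0(z)$ or $f=\varphi(x,y)+g_0(z)$. As $\varphi$ represents all units, $f$ is universal unless (A) holds.

If the rank is at most one, then the quadratic part of $f$ is congruent to a multiple of $x^2$ in suitable coordinates. (For even $q$, the reduction of $A$ is alternating and hence zero, and the residue field is perfect.) If that multiple is zero, or if $y$ or $z$ occurs in the reduction of $f$, then $f$ is universal by Hensel's lemma. Otherwise (B) or (C) holds. In these cases $A_{11}\in2\ring_\p$, the other diagonal entries are divisible by $2\pi$, and the off-diagonal entries are divisible by $\pi$. This proves (2).

For (3), choose $\bz$ such that $f(\bz)-f(0)$ is a unit. Since $2(f(\bz)-f(0))=(\nabla f(\bz)+\nabla f(0))\cdot\bz$, there is $\bx\in\{0,\bz\}$ such that $c=\nabla f(\bx)\cdot\bz$ satisfies $2\in c\,\ring_\p$. Then $f(\bx+8t\bz)=f(\bx)+8c(t+c't^2)$ with $c'\in2\ring_\p$, and $t+c't^2$ takes every value in $\ring_\p$.
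\end{proof}

The next lemma is a version of Watson's descent; compare \cite[Lemma 3.3]{co} and \cite[\S4]{cr}. A set has {\em length at most $t$} if its indicator function is a sum of at most $t$ terms, each of which is plus or minus the indicator function of a residue class.

\begin{lem}\label{descent}
For every coset $X_0$ over $F$ there is a coset $X$ over $F$ with $e(X)\leq e(X_0)$ and the following property. If $f_\p$ is not universal, then it has type {\rm(B)} or {\rm(C)}, and it represents a set $\mathcal A_\p\subseteq\ring_\p$ of measure $\rho_\p\geq\frac12$ and length at most $q+1$, defined by classes with moduli dividing $\p^3$. If $q=3$, then $\rho_\p=\frac{16}{27}$.
\end{lem}
\begin{proof}
Suppose that a coset $X$ has type (A) or (B) at $\p$. In the coordinates of Lemma \ref{types}, the condition $f_\p\equiv0\bmod\p$ defines a subcoset $X'$ of index $q^2$ or $q$ respectively, which agrees with $X$ at all other primes. Membership of $\bx\in X$ in $X'$ depends only on $Q(\bx)$. So every exception of $X'$ is an exception of $X$.

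Choose $X$ with $D$ minimal subject to $e(X)\leq e(X_0)$. Type (B) does not occur, since it would give $D(X')\leq q^{2-3}D$. At a prime of type (A), $g$ is not constant modulo $\p$, since otherwise $D(X')\leq q^{4-6}D$. Now replace $X$ by $X'$ once at each prime of type (A). The new local polynomial is $\pi\varphi(x,y)+g(z)$. If it is neither universal nor of type (C), then we may assume that $g\equiv uz^2$, and that $g=uz^2$ when $q$ is odd.

In type (C), Hensel's lemma gives $q/2$ whole classes modulo $\p$. Consider the remaining case. If $q$ is even, let $z$ run through representatives modulo $\p$. Then so does $g(z)$, and every $a$ with $\ord_\p(a-g(z))=1$ is represented. These $a$ form the complement of $q$ classes modulo $\p^2$. If $q$ is odd, take the $(q-1)/2$ classes modulo $\p$ in $u\ring_\p^{\times2}$, together with the elements of order one. The measure is $(q^2+q-2)/(2q^2)$. If $q=3$, add the class $u\pi^2$ modulo $\p^3$.
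\end{proof}

We will also use the dual lattice $L^*=\{\by\in V:\Tr b(\by,L)\subseteq\z\}$. The Gram matrix of $(L_\p^*,b)$ is $A_\p^{-1}$ times a generator of $(\fd^2\fn)_\p^{-1}$. In particular,
\begin{equation}\label{dual}
b(\by,\by)\,\fd^2\fD\fn\subseteq\fm\qquad\text{for all }\by\in L^*,
\end{equation}
and the same holds locally.

\section{Cosets over Fields of Fixed Degree}\label{fixed}

In this section implied constants may depend on $n$, and on $\epsilon$ where it occurs. Fix a smooth function $w\geq0$ with integral $1$ and support in $[2n^2,3n^2]^n$. For $T\in\R_{>0}^n$ put
$$w_T(a)=w(a_1/T_1,\ldots,a_n/T_n),\qquad Y(T)=T_1\cdots T_n/\N\fn.$$

\begin{lem}\label{poisson}
For every $c\in F$ and every fractional ideal $\fa$,
$$\sum_{a\in c+\fa}w_T(a)=\frac{T_1\cdots T_n}{\Delta^{1/2}\N\fa}+O(\Delta^{1/2}).$$
\end{lem}
\begin{proof}
A box parallel to the axes with volume less than $\N\fc$ contains at most one point of any translate of an ideal $\fc$. So a box of volume $t$ contains $O(1+t/\N\fc)$ such points. If it is centered at the origin, it contains $O(t/\N\fc)$ nonzero elements of $\fc$. Take $\fc=(\fa\fd)^{-1}$. By the rapid decay of $\widehat w$, we get $\sum_{0\neq\xi\in\fc}|\widehat w(T\xi)|\ll\Delta\N\fa/(T_1\cdots T_n)$. Now apply Poisson summation.
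\end{proof}

Call a nonzero $\by\in L^*$ {\em $T$-short} if $T_i\,b(\by,\by)_i\leq1$ for all $i$. Call $T$ {\em good} if there is no $T$-short vector. By (\ref{dual}), $T$ is good whenever $Y(T)>\Delta^2D$.

\begin{lem}\label{good}
If $T$ is good, then every $a$ with $w_T(a)\neq0$ is totally greater than some element of $Q(X)$, and
$$\sum_{a\in Q(X)}w_T(a)\ll Y(T)^{3/2}\Delta^{-3/2}D^{-1/2}.$$
\end{lem}
\begin{proof}
Give $V\otimes_\q\R$ the norm $\|\bx\|^2=\sum b(\bx,\bx)_i/T_i$. The dual of $L$ is $L^*$ with squared norm $\sum T_ib(\by,\by)_i$, which exceeds $1$ for $\by\neq0$. The covering radius of a $\z$-lattice times the least length of a nonzero dual vector is at most half the rank \cite{ba}. So $L$ has covering radius at most $3n/2$. Hence some $\bx\in X$ has $Q(\bx)_i\leq\frac98n^2T_i$ for all $i$. Also, $L$ has covolume $\Delta^{3/2}D^{1/2}Y(T)^{-3/2}$, and the Voronoi cells of the points $\bx\in X$ with $w_T(Q(\bx))\neq0$ lie in a ball of radius $O(1)$.
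\end{proof}

\begin{prop}\label{sparse}
There is $c=c(n)>0$ with the following property. Let $\Delta D$ be sufficiently large, and let $K\geq2$ satisfy $K<\N\fm$ or $K\leq(\log\Delta D)^c$. For every $T^0$ with $Y(T^0)=\Delta^2D/K$ there is a good $T$ such that $Y(T)\geq Y(T^0)$, $\log(T_i/T_i^0)\ll\log K$ for all $i$, and
\begin{equation}\label{few}
\sum_{a\in Q(X)}w_T(a)\ll K^{-1/2}\,Y(T)\Delta^{-1/2}.
\end{equation}
\end{prop}
\begin{proof}
Put $T_i^1=T_i^0K^{3(i-(n+1)/2)}$, so that $Y(T^1)=Y(T^0)$. If $T^0$ or $T^1$ is good, we are done by Lemma \ref{good}. Otherwise let $\by_j$ be $T^j$-short for $j=0,1$. By (\ref{dual}), the ideal $\fc_j=b(\by_j,\by_j)\fd^2\fD\fn$ lies in $\fm$, and
$$\N\fc_j=K\prod_iT_i^j\,b(\by_j,\by_j)_i\leq K.$$
So $\N\fm\leq K$, and each factor in the product lies in $[1/K,1]$. It follows that the algebraic integer $\N\fc_0\cdot b(\by_1,\by_1)/b(\by_0,\by_0)$ has $n$ distinct conjugates, all at most $K^{O(1)}$. Therefore $\Delta\leq K^{O(1)}$. Since now $K\leq(\log\Delta D)^c$, a small choice of $c$ ensures that $D$ is large and
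\begin{equation}\label{tiny}
\Delta^2K\leq(\log D)^{1/10}.
\end{equation}

Take $T=(2K)^{1/n}T^0$, which is good because $Y(T)=2\Delta^2D$. Write $\by=\by_0$. If $\bx\in X$ and $w_T(Q(\bx))\neq0$, then $t=b(\bx,\by)$ lies in a fixed translate of $\fd^{-1}$, and $t_i^2\ll K^{1/n}$ by the Cauchy--Schwarz inequality. So there are $O(\Delta K^{1/2})$ possibilities for $t$. Fix one that occurs. Then $Q(\bx)=c_t+Q(\bz)$, where $c_t=t^2/(2b(\by,\by))$ and $\bz$ is the projection of $\bx$ to $\by^\perp$. We will sieve these values.

Let $E$ be the totally imaginary quadratic extension of $F$ over which $\by^\perp$ is isotropic. The discriminant of $\by^\perp$ generates $\fc_0$ times the square of an ideal. Hence $|d_E|\leq4^n\Delta^2K\ll(\log D)^{1/10}$. We use the effective prime ideal theorem \cite{lo} with Stark's bound for the exceptional zero \cite{st}: a field of bounded degree and discriminant $O((\log x)^{2/5})$ has $\operatorname{Li}(x)+O(x\exp(-c'\sqrt{\log x}))$ prime ideals of norm at most $x$. Thus, in both $F$ and $E$, the reciprocal norms of the primes with norm between $\exp((\log D)^{1/4})$ and $\exp((\log D)^{1/2})$ have sum $\frac14\log\log D+O(1)$. A split prime of $F$ contributes twice to the sum for $E$, and only $O(\log D)$ primes divide $2\fD\fc_0$. So the set $\mathcal P$ of primes $\p\nmid2\fD\fc_0$ in this range that are inert in $E$ satisfies
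$$\tfrac18\log\log D-O(1)\leq H:=\sum_{\p\in\mathcal P}\frac{q-1}{q^2}\ll\log\log D.$$

Let $\p\in\mathcal P$. Then $L_\p$ is $\fn_\p$-modular, and $\bv\in L_\p$ because $2b(\bv,L)\subseteq\fn$. Since $\p\nmid\fc_0$, the lattice $L_\p$ is the orthogonal sum of its intersection with $F_\p\by$ and an anisotropic modular plane. Therefore $Q(\bv)$ and $c_t$ lie in $\fn_\p$, and $Q(\bx)$ avoids the set
$$\{a:\ord_\p(a-c_t)=\ord_\p\fn+1\}.$$
This set has length at most two and density $(q-1)/q^2$ in $Q(\bv)+\fn$. Apply inclusion-exclusion, truncated at the least even integer $r\geq10H$, together with Lemma \ref{poisson}. The sum of $w_T$ over the values belonging to $t$ is at most
$$\frac{Y(T)}{\Delta^{1/2}}\Big(e^{-H}+\sum_{j>r}\frac{H^j}{j!}\Big)+O\big(\Delta^{1/2}(2|\mathcal P|+1)^r\big)\ll\frac{Y(T)}{\Delta^{1/2}}(\log D)^{-1/8},$$
because $(2|\mathcal P|+1)^r\ll D^{1/2}$. Summing over $t$ and using (\ref{tiny}) gives (\ref{few}).
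\end{proof}

\begin{proof}[Proof of Theorem \ref{bounds}(1)]
At each dyadic prime choose a class modulo $16$ represented by $f_\p$. At an odd prime of type (A) we have $\p\mid\fD$, and $f_\p$ represents the complement of one class modulo $\p$. At an odd prime of type (B) we have $\p\mid\fm$ and $\p^2\mid\fD$, and $f_\p$ represents $(q-1)/2$ classes modulo $\p$. These conditions define a set $\mathcal A\subseteq Q(\bv)+\fn$ of numbers represented at every $\p$. Its length is at most $D^{1/2}\prod_{\p\mid\fD}2\ll D^{2/3}$, and its density is
$$\rho\gg\prod_{\p\mid\fm}\frac12\prod_{\p\mid\fD}\Big(1-\frac1q\Big)\gg(\N\fm)^{-\epsilon}(\log\log9D)^{-n}.$$
Put $K=C\rho^{-2}$, where $C=C(n)$ is large. If $K\geq\N\fm$, the last estimate gives $K\ll(\log\log9D)^{3n}$. So Proposition \ref{sparse} applies. For the resulting $T$, Lemma \ref{poisson} gives
$$\sum_{a\in\mathcal A}w_T(a)=\rho Y(T)\Delta^{-1/2}+O(\Delta^{1/2}D^{2/3})\geq\tfrac12\rho Y(T)\Delta^{-1/2}.$$
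Comparing with (\ref{few}), we find $\gg\rho^3\Delta^{3/2}D$ exceptions in the support of $w_T$. By Lemma \ref{good}, each is totally greater than an element of $Q(X)$.

The logarithmic embeddings of these exceptions lie within $O(\log K)$ of $\log T^0$. Integrate their number as $\log T^0$ runs through a fundamental domain for the units in the hyperplane $Y(T^0)=\Delta^2D/K$. The generators of one principal ideal contribute $O((\log K)^{n-1})$ in total. So the number of ideals is $\gg R\rho^3\Delta^{3/2}D/(\log K)^{n-1}$. Since $\rho\gg D^{-\epsilon}$ for every $\epsilon>0$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{overz}]
Write $f=Q(\bx+\bv)+c$ and take $X=\z^3+\bv$, so that $\fn=\z$. Part (1) is the case $n=1$ of Theorem \ref{bounds}(1). For (2), apply Proposition \ref{sparse} with $K$ a large absolute constant, and Lemma \ref{poisson} to $Q(\bv)+\z$. For large $D$ this gives $\gg D$ integers above $m_f$ that $f$ does not represent.
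\end{proof}

\section{Lines of Bounded Height}\label{lines}

Let $\Lambda$ be an $\ring$-lattice with a Euclidean norm at each real place. At a prime $\p$, let $\|\by\|_\p$ be the maximum norm in a basis of $\Lambda_\p$, where a prime element has absolute value $1/q$. These norms induce norms on the dual space and on exterior powers. For a subspace $W$ of $F\Lambda$ with basis $\by_1,\ldots,\by_k$, and for distinct lines $\ell=F\by$ and $\ell'=F\by'$, put
$$h(W)=\prod_v\|\by_1\wedge\cdots\wedge\by_k\|_v^{1/n},\qquad\delta(\ell,\ell')=\prod_v\left(\frac{\|\by\wedge\by'\|_v}{\|\by\|_v\|\by'\|_v}\right)^{1/n}.$$
We call $h(W)$ the {\em height} of $W$ and write $h(\Lambda)$ for $h(F\Lambda)$. If $W^\perp$ is the annihilator of $W$ in the dual space, then $h(W)=h(\Lambda)h(W^\perp)$, since $\det W\cong\det(F\Lambda)\otimes\det W^\perp$ isometrically at every place.

Let $\theta n$ be the number of prime ideals of norm $2$, so that $0\leq\theta\leq1$. Define
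$$C_1=\tfrac12\,2^{-2\theta/3},\qquad C_2=16e^{-3}\,2^{-8\theta/21}.$$
The proof of the next lemma adapts the averaging argument of Bassalygo and Elias from coding theory.

\begin{lem}\label{packing}
Let $j\in\{1,2\}$, $\epsilon>0$, and $1\leq M\leq M_0$. Suppose that $\Lambda$ has rank $j+1$ and that $n$ is large in terms of $\epsilon$ and $M_0$. Then any set of at least $(e^\epsilon M)^n$ lines contains distinct $\ell,\ell'$ with $\delta(\ell,\ell')^j\leq e^\epsilon C_j/M$.
\end{lem}
\begin{proof}
Let $\sigma$ be the invariant probability measure on $\mathbb P^j(\R)$, and let $d(x,y)$ be the sine of the angle between $x$ and $y$. For $0<\lambda\leq1$, let $\nu$ be the image of $\sigma$ under $g=\operatorname{diag}(1,\lambda,\ldots,\lambda)$. Put
$$\kappa=\int\log\frac{d\nu}{d\sigma}\,d\nu,\qquad I=\iint\log d(x,y)\,d\nu(x)\,d\nu(y).$$
We claim that
\begin{equation}\label{energy}
I+\kappa=\log\tfrac12\quad(j=1),\qquad2I+\kappa\leq\log(16e^{-3})\quad(j=2).
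\end{equation}
For a unit vector $y$, the density of $\nu$ at $gy$ is $|gy|^{j+1}/\lambda^j$. So $\kappa=(j+1)a-j\log\lambda$, where $a=\int\log|gy|\,d\sigma$. If $j=1$, then $I=\log\lambda-\log2-2a$, as required. If $j=2$, put $\mu=1-\lambda^2$. The direction of the cross product of two independent uniform unit vectors is uniform, and the logarithm of its length has mean $\log2-1$. Hence $I=\log\lambda+\log2-1+a'-2a$, where
$$a=\frac12\int_0^1\log\big(1-\mu(1-u^2)\big)\,du,\qquad a'=\frac12\int_0^1\log(1-\mu u^2)\,du.$$
Thus $2I+\kappa=2\log2-2+2a'-a$. The series
$$2a'-a=\sum_{k\geq1}\frac{\mu^k}{k(2k+1)}\left(\frac12\prod_{i=1}^k\frac{2i}{2i-1}-1\right)$$
has nonnegative coefficients, and its value at $\mu=1$ is $2\log2-1$. This proves (\ref{energy}).

As $\lambda$ goes from $1$ to $0$, $\kappa$ goes continuously from $0$ to $\infty$. Choose $\lambda$ with $\kappa=\log M$. It lies in a compact subset of $(0,1]$ depending only on $M_0$, so the estimates below are uniform. Let $\epsilon'=\epsilon/10$, and put
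$$\phi(x,y)=\tfrac12\log(d(x,y)^2+\eta),\qquad U(x)=\int\phi(x,y)\,d\nu(y),\qquad I'=\int U\,d\nu,$$
where $\eta>0$ is so small that $I'\leq I+\epsilon'$. The kernels $e^{-td(x,y)^2}=e^{-t}e^{t\langle x,y\rangle^2}$ are positive definite for $t>0$, and $\log(1+s/\eta)=\int_0^\infty(1-e^{-ts})e^{-\eta t}\,dt/t$. So $\phi$ is negative semidefinite on signed measures of total mass zero. For any points $x^1,\ldots,x^m$ this gives
\begin{equation}\label{negative}
\frac1{m^2}\sum_{r,s}\phi(x^r,x^s)\leq\frac2m\sum_rU(x^r)-I'.
\end{equation}

Let $\mathcal T\subseteq\mathbb P^j(\R)^n$ be the set where the means of $U$ and of $\log(d\nu/d\sigma)$ over the $n$ coordinates are at most $I'+\epsilon'$ and $\kappa+\epsilon'$ respectively. For large $n$, Chebyshev's inequality gives $\nu^n(\mathcal T)\geq\frac12$, and hence $\sigma^n(\mathcal T)\geq\frac12(e^{\epsilon'}M)^{-n}$. Fix a large integer $m$. Our lines give points of $\mathbb P^j(\R)^n$. Averaging over independent rotations of the $n$ factors shows that, for large $n$, some rotation carries $m$ of them into $\mathcal T$. Apply (\ref{negative}) to these at each real place. The diagonal terms contribute $(\log\eta)/(2m)$. So, if $m$ is large, the real places contribute at most $I+4\epsilon'$ to the mean of $\log\delta(\ell,\ell')$ over distinct pairs of these $m$ lines.

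If $q=2$, then $\mathbb P^j(\ring/\p^k)$ has $t_k=(2^{j+1}-1)2^{j(k-1)}$ points. By the Cauchy--Schwarz inequality, a proportion at least $1/t_k-1/(m-1)$ of our pairs are congruent modulo $\p^k$. The sum $s_j=\sum_{k\geq1}1/t_k$ is $2/3$ for $j=1$ and $4/21$ for $j=2$. Hence, for large $m$, the primes of norm $2$ contribute at most $-\theta s_j\log2+\epsilon'$ to the mean. The other primes contribute at most $0$. So some pair has $\log\delta\leq I-\theta s_j\log2+5\epsilon'$, and (\ref{energy}) finishes the proof.
\end{proof}

\begin{prop}\label{count}
Suppose that $\Lambda$ has rank three, that $h(\Lambda)\geq1$, and that all lines and planes have height at least $2/3$. Put
$$G(x)=\max\{1,\,C_2x^2,\,C_1C_2x^3\}.$$
If $x\leq x_0$ and $n$ is large in terms of $\epsilon>0$ and $x_0$, then there are at most $(e^\epsilon G(x))^n$ lines of height at most $x$.
\end{prop}
\begin{proof}
For distinct lines $\ell,\ell'$ and distinct planes $P,P'$ we have
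\begin{equation}\label{join}
h(\ell+\ell')=h(\ell)h(\ell')\delta(\ell,\ell'),\qquad h(P\cap P')\leq h(P)h(P')\delta(P^\perp,P'^\perp).
\end{equation}
The second relation follows from the first by duality, since $h(\Lambda)\geq1$. We bound lines and planes together. Let $\Phi(x)$ be the least nonnegative number such that, for every $x'\leq x$, there are at most $(\Phi(x)G(x'))^n$ lines, and at most that many planes, of height at most $x'$. Then $\Phi(x)=0$ for $x<2/3$. Let $\eta>0$ be small. We use Lemma \ref{packing} with $\eta^2$ in place of $\epsilon$.

In a plane of height $y$, distinct lines of height at most $x$ have $\delta\geq y/x^2$. By the case $j=1$ of the lemma, their number is at most
\begin{equation}\label{pencil}
\big(e^{3\eta^2}\max\{1,C_1x^2/y\}\big)^n.
\end{equation}
Call a line of height at most $x$ {\em isolated} if no other such line has $\delta^2\leq e^{-2\eta}C_2/G(x)$ with it. By the case $j=2$, there are at most $(e^{2\eta+2\eta^2}G(x))^n$ isolated lines. By (\ref{join}), every other line of height at most $x$ lies in a plane whose height $y$ satisfies
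$$2/3\leq y\leq e^{-\eta}x^2\sqrt{C_2/G(x)}.$$
In this range $y\leq e^{-\eta}x$ and $y^2\leq x/C_1$. So $G(y)\leq G(x)$, and since $C_1\leq\frac23C_2$,
$$G(y)\,C_1x^2/y=\max\{C_1x^2/y,\ C_1C_2x^2y,\ C_1^2C_2x^2y^2\}\leq G(x).$$
Divide the range of $y$ into $O_{x_0}(n)$ intervals of ratio at most $e^{1/n}$ and use (\ref{pencil}). We find at most $(e^{4\eta^2}\Phi(e^{-\eta}x)G(x))^n$ lines that are not isolated.

This argument used (\ref{join}) only as an upper bound, so it also applies with lines and planes interchanged. Therefore
$$\Phi(x)\leq e^{5\eta^2}\max\{e^{2\eta},\Phi(e^{-\eta}x)\}.$$
After $O_{x_0}(1/\eta)$ iterations the argument of $\Phi$ is below $2/3$. So $\Phi(x_0)\leq\exp(O_{x_0}(\eta))$, which is at most $e^\epsilon$ for small $\eta$.
\end{proof}

\section{Cosets over Fields of Large Degree}\label{large}

In this section implied constants are independent of $F$ and $X$. Let $\gamma$ be Euler's constant. We need the unconditional discriminant bound of Odlyzko and Poitou \cite{od, po} with the terms from small primes retained (see also \cite{tv}). For totally real fields it gives, as $n\to\infty$,
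\begin{equation}\label{odlyzko}
\log\Delta\geq n\big(\log(4\pi e^{1+\gamma})-o(1)\big)+4\sum_{\N\p\leq8}\ \sum_{k=1}^4\frac{\log q}{q^k+1}.
\end{equation}
Here $4\pi e^{1+\gamma}>60.8$. We also need the following form of Zimmert's regulator bound. The proof follows his method \cite{zi}.

\begin{lem}\label{zimmert}
Let $\beta>0$ be sufficiently small, and let $n$ be large in terms of $\beta$. Then the partial zeta function of every ideal class $\mathcal K$ satisfies
$$\zeta(1+\beta,\mathcal K)\leq2^nR/7.1^n.$$
In particular, $R\geq3.55^n$.
\end{lem}
\begin{proof}
Put
$$J(s)=\frac{\Gamma(\frac{1-s}2)}{\Gamma(\frac{1+s}2+2\beta)},\qquad\Psi(s)=7.11^{-ns}J(s)^n\zeta(1-s,\mathcal K),$$
and $k(s)=s/((s+\beta)(s+1)(s+1+4\beta))$. By the functional equation,
$$\Psi(s)=7.11^{-ns}\Big(\frac{\Delta}{\pi^n}\Big)^{s-1/2}\left(\frac{\Gamma(\frac s2)}{\Gamma(\frac{1+s}2+2\beta)}\right)^n\zeta(s,\fd\mathcal K^{-1}).$$
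By the beta integral, the last gamma quotient is the Laplace transform of a positive measure. So is its product with $s/(s+1+4\beta)$, which equals $\Gamma(\frac s2+1)/\Gamma(\frac{3+s}2+2\beta)$. Hence, for $\re s>1$, $\Psi k$ is the two-sided Laplace transform of a continuous nonnegative function, and $\frac1{2\pi i}\int_{(2)}\Psi k\,ds\geq0$.

Move the contour to $\re s=-2\beta$, where $|J(s)|=1$. The residue of $\Psi$ at $1$ is $2^{n-1}R\,(7.11\,\Gamma(1+2\beta))^{-n}$. Its pole at $0$ is cancelled by $k$, and $k$ has a negative residue at $-\beta$. We obtain
$$\big(7.11^\beta J(-\beta)\big)^n\zeta(1+\beta,\mathcal K)\ll_\beta\frac{2^nR}{(7.11\,\Gamma(1+2\beta))^n}+7.11^{2\beta n}\zeta(1+2\beta,\mathcal K).$$
Now $\log J(-\beta)=\beta\log(4e^\gamma)+O(\beta^2)$ and $4e^\gamma>7.12$. So for small $\beta$ and large $n$ the last term can be absorbed into the left side. The lemma follows.
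\end{proof}

From now on $X$ is a coset as in Lemma \ref{descent}, and $n$ is large. Let $\mathcal S$ be the finite set of primes at which $f_\p$ is not universal. The sets $\mathcal A_\p$ define a set $\mathcal A\subseteq Q(\bv)+\fn$ of numbers represented at every $\p$. It has density $\rho=\prod_{\mathcal S}\rho_\p$ and length at most $\prod_{\mathcal S}(q+1)$.

\begin{lem}\label{products}
We have
$$\rho^2\N\fm\geq1,\qquad\rho^4D\geq2^{(1-2\theta)n},\qquad\rho^3D\geq2^{(1-\theta)n},$$
and
$$\Theta:=\rho^3\Delta D\prod_{\p\in\mathcal S}(q+1)^{-1}\geq120^n.$$
\end{lem}
\begin{proof}
For $\p\in\mathcal S$, we have $\rho_\p^2q\geq1$ if $q\geq3$, and $\rho_\p\geq\frac12$ and $\p^2\mid\fm$ if $q=2$. Also, by Lemma \ref{types},
$$D\geq2^n\prod_{\p\in\mathcal S}q^2\prod_{\p\notin\mathcal S,\ q=2}\frac12.$$
The first three inequalities follow. In the last one, a prime in $\mathcal S$ contributes at least $q^2/(8(q+1))$. This exceeds $1$ for $q\geq9$. For $q=2,3,4$ it equals $\frac16,\frac9{32},\frac25$, and for $q=5,7,8$ it exceeds $\frac12$. On the other hand, each prime of norm $2,3,4$ contributes a factor greater than $7,4,3$ respectively to the bound for $\Delta$ in (\ref{odlyzko}), and each prime of norm $5,7,8$ contributes more than $2$.
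\end{proof}

We will sum modulo units. Suppose that a set of nonzero numbers and a function on it are invariant under a group $U$ of totally positive units of finite index. Then $\sum'$ denotes the sum over the $U$-orbits divided by the regulator of $U$. For a set of nonzero vectors we divide instead by the regulator of $U^2$. These sums do not depend on $U$, and we always take $U$ small enough to preserve the cosets and residue classes involved. A full $\ring^\times$-orbit has weight $2/R$ for numbers and $4/(2^nR)$ for vectors.

Fix $\alpha=0.415$ and $\epsilon=10^{-3}$. Put
$$Y=\Big(\frac{\alpha^2}{2\pi^2}\Big)^n\rho^2\Delta^2D\,\N\fn,\qquad B=\frac{\rho Y}{\Gamma(\frac52)^n\Delta^{1/2}\N\fn},$$
$$m(s)=e^{\epsilon s^2}\frac{\Gamma(s)}{\Gamma(s+\frac32)},\qquad m_1(s)=(1-100^{-s})\,m(s).$$
Numerically,
\begin{equation}\label{sizeB}
0.99^nB\geq0.00649^n\rho^3\Delta^{3/2}D.
\end{equation}
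The function $m$ is the Mellin transform of the multiplicative convolution $w$ of $(1-u)_+^{1/2}/\Gamma(\frac32)$ with a Gaussian in $\log u$. Thus $w$ is positive and decreasing, and $m_1$ is the Mellin transform of $w(u)-w(100u)$. So the functions $W$ and $W_1$ with Mellin transforms $Y^sm(s)^n$ and $Y^sm_1(s)^n$ satisfy $0\leq W_1\leq W$. Since $|m_1(it)|\leq m_1(0)<5.2$, Mellin inversion also gives $W_1\ll5.2^n$.

\begin{prop}\label{eligible}
Let $\mathcal A^+$ be the set of totally positive elements of $\mathcal A$. Then
$$\psum_{a\in\mathcal A^+}W_1(\N a)\geq\tfrac12\,0.99^nB.$$
\end{prop}
\begin{proof}
Let $c+\fa$ be one of the classes used to define $\mathcal A$, and let $Z(s)=\sum'(\N a)^{-s}$, summed over its totally positive elements. We use Hecke's functional equation (see \cite[Ch.~VII]{ne}), averaged over the $2^n$ sign characters. The function $Z$ has polynomial growth in vertical strips, and its only pole is a simple one at $1$ with residue $(\Delta^{1/2}\N\fa)^{-1}$. For $\re s<0$,
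$$Z(s)=\frac{\Gamma(1-s)^n}{\Delta^{1/2}\N\fa}\psum_{0\neq\xi\in(\fa\fd)^{-1}}e^{2\pi i\Tr c\xi}\prod_{j=1}^n(2\pi i\xi_j)^{s-1}.$$
In $\frac1{2\pi i}\int_{(2)}Y^sm_1(s)^nZ(s)\,ds$, move the contour to $\re s=-\beta$, where $\beta$ is a small absolute constant. The residues at $1$, summed with signs over the classes, give $(0.99e^\epsilon)^nB$.

To bound the remaining integral, put $g(s)=|m_1(s)\Gamma(1-s)|e^{\pi|\operatorname{Im}s|/2}$. We have $|\Gamma(it)\Gamma(1-it)|=\pi/\sinh\pi|t|$ and $|\Gamma(\frac32+it)|^2=\pi(\frac14+t^2)/\cosh\pi t$. Since $e^{\pi|t|}\leq2\cosh\pi t$ and $x\coth x\leq1+|x|$, it follows that
$$g(it)\leq\sqrt{2\pi}\,\log100\,\frac{|t|+1/\pi}{\sqrt{t^2+1/4}}\leq\sqrt{2\pi}\,\log100\,\sqrt{1+4/\pi^2}<13.69.$$
The function $g$ is continuous and has Gaussian decay near the imaginary axis. So $g(-\beta+it)\leq13.7$ for all $t$ if $\beta$ is small. By Lemma \ref{zimmert},
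$$\psum_\xi(\N\xi)^{-1-\beta}\leq2(2/7.1)^n(\Delta\N\fa)^{1+\beta}.$$
As $13.7/(7.1\pi)<0.615$, the integral is $O(0.615^n\Delta^{1/2}(\Delta\N\fa/Y)^\beta)$.

Since $D\geq\prod_{\mathcal S}q^2$, we have $\N\fa\leq D^{3/2}\N\fn$ and $\rho^{-2}\leq D$. Also $8(q+1)\leq q^{3/2}$ for all but $O(n)$ primes, so $D^{1/4}\leq e^{O(n)}\Theta$. Hence $\Delta\N\fa/Y\leq e^{O(n)}\Theta^6\leq\Theta^{O(1)}$. Sum over the classes and use (\ref{sizeB}). The total error divided by $0.99^nB$ is $O(95^n\Theta^{-1+O(\beta)})$. For small $\beta$ this tends to $0$ as $n\to\infty$, by Lemma \ref{products}.
\end{proof}

\begin{prop}\label{points}
We have
$$\psum_{0\neq\bx\in X}W(\N Q(\bx))\ll0.985^nB.$$
\end{prop}
\begin{proof}
Give $\Lambda=L^*$ the norms $\|\by\|_i^2=(\rho^2\Delta^2D\,\N\fn)^{1/n}b(\by,\by)_i$, and put $r(\by)=\prod_i\|\by\|_i^{1/n}$. The entries, the $2\times2$ minors, and the determinant of $A_\p^{-1}$ lie in $(\fm\fD^{-1})_\p$, $\fD_\p^{-1}$, and $\fD_\p^{-1}$ respectively. Apply the product formula to Gram determinants, and use the description of $L_\p^*$ preceding (\ref{dual}). For every line $\ell$ and plane $P$ we get
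$$h(\ell)^{2n}\geq\rho^2\N\fm,\qquad h(P)^{2n}\geq\rho^4D,\qquad h(\Lambda)^{2n}\geq\rho^6D^2.$$
By Lemma \ref{products}, $h(\ell)\geq1$, $h(P)\geq2^{1/2-\theta}$, and $h(\Lambda)\geq2^{1-\theta}$. So Proposition \ref{count} applies after the real norms are divided by $2^{(1-\theta)/3}$. Note that
$$2^{-2(1-\theta)/3}C_2\leq16e^{-3}2^{-8/21}<0.612,\qquad2^{-(1-\theta)}C_1C_2\leq4e^{-3}<0.2.$$
Let $r_0$ be a large absolute constant. For $1\leq r\leq r_0$, the number of lines of height at most $r$ is therefore at most $(e^\epsilon\max\{1,0.612r^2,0.2r^3\})^n$.

For every $r\geq1$, that number is at most $(Cr^4)^n$, where $C$ denotes an absolute constant which may change from line to line. Indeed, $\mathbb P^2(\R)$ can be divided into $O(r^4)$ cells of diameter at most $1/(2r^2)$. Two such lines lying in the same cell at every real place would span a plane of height at most $\frac12$, which is impossible.

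The nonzero vectors of $\Lambda\cap\ell$, modulo units, correspond to the integral ideals $\fa$ in one class, with $r(\by)^n=h(\ell)^n\N\fa$. In particular $r(\by)\geq1$. Take $\beta$ small, with $r_0^\beta\leq e^\epsilon$. Lemma \ref{zimmert} gives
$$\psum_{r(\by)\leq r}1\leq\frac4{7.1^n}\sum_{h(\ell)\leq r}\Big(\frac r{h(\ell)}\Big)^{n(1+\beta)}.$$
Grouping the heights into intervals of ratio $e^{1/n}$, we obtain
\begin{equation}\label{vectors}
\psum_{r(\by)\leq r}1\leq\begin{cases}\big(e^{3\epsilon}\max\{r,\,0.612r^2,\,0.2r^3\}/7.1\big)^n&\text{if }1\leq r\leq r_0,\\ (Cr^4)^n&\text{if }r\geq1.\end{cases}
\end{equation}

Now put $\Xi(s)=(2\pi)^{-ns}\Gamma(s)^n\sum'_{0\neq\bx\in X}(\N Q(\bx))^{-s}$, and let $v_L=(\Delta^3D\,\N\fn^3)^{1/2}$ be the covolume of $L$ for $\Tr b$. Poisson summation gives
$$\sum_{\bx\in X}e^{-\pi\sum t_jb(\bx,\bx)_j}=\frac{(t_1\cdots t_n)^{-3/2}}{v_L}\sum_{\by\in L^*}e^{2\pi i\Tr b(\bv,\by)}e^{-\pi\sum b(\by,\by)_j/t_j}.$$
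Take the Mellin transform over $\R_{>0}^n/U^2$, as in Hecke's argument. It shows that $\Xi$ is meromorphic and bounded in vertical strips away from its poles. It has a simple pole at $\frac32$ with residue $1/v_L$. Its only other pole occurs when $0\in X$; it is simple, lies at $0$, and has residue $-1$. For $\re z>\frac32$,
$$\Xi(\tfrac32-z)=v_L^{-1}\pi^{-nz}\Gamma(z)^n\psum_{0\neq\by\in L^*}e^{2\pi i\Tr b(\bv,\by)}(\N b(\by,\by))^{-z}.$$
The sum in the proposition equals
$$\frac1{2\pi i}\int_{(2)}((2\pi)^nY)^s\,e^{n\epsilon s^2}\,\Gamma(s+\tfrac32)^{-n}\,\Xi(s)\,ds.$$
Move the contour to $\re s=-1$ and discard the negative residue at $0$, if present. The definitions give
$$((2\pi)^nY)^{3/2}/v_L=(3\pi\alpha/2)^nB,\qquad(2\pi^2)^nY\,\N b(\by,\by)=(\alpha r(\by))^{2n}.$$
So the sum is at most
\begin{equation}\label{expansion}
\Big(\frac{3\pi\alpha}2\Big)^nB\left(\Big(\frac{e^{9\epsilon/4}}2\Big)^n+\psum_{\by\neq0}|H(r(\by))|\right),
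\end{equation}
where
$$H(r)=\frac1{2\pi i}\int_{(5/2)}\left(e^{\epsilon(3/2-z)^2}(\alpha r)^{-2z}\frac{\Gamma(z)}{\Gamma(3-z)}\right)^ndz.$$
The integrand is holomorphic for $\re z>0$. On the lines $\re z=\frac12,1,\frac32$, the modulus of $\Gamma(z)/\Gamma(3-z)$ is at most $\frac43,1,1$ respectively. On $\re z=\frac52$ it is $O(|z|^2)$. Hence
$$H(r)\ll\left(e^\epsilon\min\Big\{\frac4{3\alpha r},\ \frac1{(\alpha r)^2},\ \frac1{(\alpha r)^3},\ \frac C{r^5}\Big\}\right)^n.$$
Combine this with (\ref{vectors}), again using intervals of ratio $e^{1/n}$. If $r_0$ is large enough, the vectors with $r(\by)>r_0$ contribute $O(2^{-n})$ to the inner sum in (\ref{expansion}). The others contribute
$$\ll\left(\frac{e^{5\epsilon}}{7.1}\max\Big\{\frac4{3\alpha},\ \frac{0.612}{\alpha^2},\ \frac{0.2}{\alpha^3}\Big\}\right)^n\leq\Big(\frac{3.554\,e^{5\epsilon}}{7.1}\Big)^n\leq0.5032^n.$$
Finally, $e^{9\epsilon/4}/2<0.5032$, $3\pi\alpha/2<1.956$, and $1.956\times0.5032<0.985$.
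\end{proof}

\begin{proof}[Proof of Theorem \ref{bounds}(2)]
By Lemma \ref{descent}, we may assume that $X$ is as above. Every element of $\mathcal A^+$ is either in $Q(X)$ or an exception. Since $W_1\leq W$, Propositions \ref{eligible} and \ref{points} show that the sum $\sum'W_1(\N a)$ over the exceptions is $\gg0.99^nB$. The generators of one ideal contribute $O(5.2^n/R)$ to it. By (\ref{sizeB}) and Lemmas \ref{zimmert} and \ref{products},
$$e(X)\gg\Big(\frac{3.55\times0.00649\times120}{5.2}\Big)^n\Delta^{1/2}\geq2^{-n}\Delta^{1/2}.$$
By (\ref{odlyzko}) we have $\Delta^{1/4}\geq2.7^n$. So $e(X)\geq\Delta^{1/4}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $e(X)\leq k$. Theorem \ref{bounds}(2) and (\ref{odlyzko}) bound $n$. Regulators are bounded below by a positive constant \cite{zi}, so Theorem \ref{bounds}(1) bounds $\Delta D$. By Hermite's theorem there are finitely many possible fields. Fix one of them, and scale $Q$ so that $\fn$ belongs to a fixed set of integral representatives of the narrow ideal classes. Then $(L,b)$ is an integral lattice with finitely many possible volumes. This leaves finitely many spaces $V$, by the Hasse--Minkowski theorem, and finitely many isometry classes of $L$, by \cite[103:4]{om}. Since $2b(\bv,L)\subseteq\ring$, there are finitely many choices of $\bv$ modulo $L$.
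\end{proof}

We close with some comments on the limits of these results. Theorem \ref{main} fails in four variables already over $\z$: adding $cx_4^2$ to the sum of three triangular numbers gives a regular polynomial for every positive integer $c$. We have not computed the degree threshold in Theorem \ref{bounds}(2). We also do not prove that the exponents in Theorem \ref{bounds}(1) are best possible, or that this bound holds uniformly in $n$.

\end{document}
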